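# On the exact critical exponents of Finitary Random Interlacements with power-law lengths

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine critical exponents of Finitary Random Interlacements (FRI) on $\mathbb Z^d$ when a fiber is longer than $n$ with probability of order $n^{-\alpha}$, where $2<\alpha<3$ and $d>2\alpha$. The phase transition is sharp and continuous. Up to multiplicative constants, the expected cluster size below the critical intensity $u_*$ is $(u_*-u)^{-1}$, and the percolation probability above it is $(u-u_*)^{1/(\alpha-2)}$. At $u_*$,
$$\mathbb P(|\mathcal C(0)|\ge n)\asymp n^{-1/(\alpha-1)},\qquad \mathbb P(0\leftrightarrow x)\asymp|x|^{2\alpha-4-d},\qquad \mathbb P(\mathcal C(0)\not\subset B(0,r))\asymp r^{-2}.$$
The proof uses no small parameter, and it applies in dimensions five and six.

## 1. Introduction

Finitary Random Interlacements (FRI) is a Poisson cloud of finite simple random walk trajectories, called fibers. Bowen [5] constructed it, with geometric lengths, as a finite counterpart of Sznitman's Random Interlacements [22]. The edges traversed by the fibers form a dependent bond percolation, which has a phase transition in the intensity $u$. The construction makes sense for any length distribution [4], and its site version is the worm model of Ráth and Rokob [21].

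Most work on this transition concerns its location $u_*$. For geometric lengths with mean $T$, infinite clusters were found in [20] and sharpness was proved in [6]. Cai and Zhang [7] then determined the order of $u_*$ as $T\to\infty$ for all $d\ge3$. Bi, Cai, Li, Ráth and Zhang [4] obtained the leading constant for $d\ge4$ and a large class of length distributions, by comparing clusters with Galton–Watson trees. For worms, $u_*>0$ when the length has a finite second moment, whereas for $d\ge5$ it vanishes for certain laws whose second moment barely diverges [21].

These results leave open how the transition takes place. For a fixed length distribution, the Galton–Watson comparison does not describe the large clusters at $u_*$. To our knowledge, no critical exponent has been determined for FRI with any length distribution. For short-range Bernoulli percolation in $d\ge3$, the known derivations of exponents are perturbative and require $d>6$ [10, 11, 13]. For marked random connection models, mean-field exponents have been derived under a triangle condition [8].

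In this paper we find five critical exponents of FRI for every length distribution with tail of order $n^{-\alpha}$, provided that $2<\alpha<3$ and $d>2\alpha$. Three of them vary continuously with $\alpha$.

**Remark 1.** A fiber of length $n$ meets about $n$ others, and it is met with probability proportional to $n$. A cluster should therefore resemble a branching process whose offspring tail has index $\alpha-1$. Our volume exponents are those of this process, as predicted for scale-free random graphs in [9].

The closest rigorous work is Hutchcroft's non-perturbative analysis of long-range Bernoulli percolation [14–17]. We take two ideas from it. The first is to bound a truncated susceptibility by showing that it would otherwise blow up when longer connections are added. The second is to control the largest cluster in a box through the BK inequality. The main new obstacle is screening. A long edge attaches to a cluster at a rate proportional to its volume, but a long fiber attaches at a rate proportional to its capacity. Without a small parameter, nothing obviously prevents the capacity of critical clusters from being much smaller than their volume. We rule this out in Section 4.2.

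## 2. Notations and preliminaries

Throughout, $2<\alpha<3$ and $d>2\alpha$, so that $d\geq5$. We fix
$$\zeta=\tfrac1{40}\min\{d/2-\alpha,\,1/2\},\qquad \kappa=20\zeta .$$

**Lattice and constants.** We write $|x|$ for the $\ell^\infty$ norm and $B(x,r)$ for its closed balls. A box of side $R$ is a translate of $[0,R)^d\cap\mathbb Z^d$. The dyadic numbers are $1,2,4,\dots$, and $\mathbf 1_0$ is the indicator of the origin. Constants $c,C$, and those implicit in $\lesssim$ and $\asymp$, depend only on $d$ and the length distribution unless indicated.

**Random walks.** Let $X$ be a simple random walk, $p_m$ the law of $X_m-X_0$, $g=\sum_mp_m$, and $X[0,n)=(X_0,\dots,X_{n-1})$. We use the standard bounds [19]
$$p_m(x)\le Cm^{-d/2}e^{-c|x|^2/m},\qquad g(x)\le C(1+|x|)^{2-d},\qquad E_0\,e^{\max_{m\le n}|X_m|/\sqrt n}\le C.$$
Also, $\sum_{m<n}p_m(x)\ge c_Kn^{1-d/2}$ for $|x|\le K\sqrt n$ and large $n$.

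**Capacity.** For finite $S$, let $e_S(x)=\mathbf 1_S(x)P_x(X\text{ never returns to }S)$ and $\mathrm{cap}(S)=\sum_xe_S(x)$. Capacity is monotone, subadditive and at most $|S|$. We have $g*e_S\le1$, with equality on $S$. By Cauchy–Schwarz,
$$|S|^2\le \mathrm{cap}(S)\,\mathcal E(S),\qquad\text{where } \mathcal E(S)=\sum_{x,y\in S}g(x-y).\tag{2.1}$$
By time reversal, for each $i\geq0$,
$$\sum_yP_y(X\text{ first visits }S\text{ at time }i,\text{ at the point }x)\ge e_S(x).\tag{2.2}$$

**Definition of FRI.** The size of a nearest-neighbor path $w=(w_0,\dots,w_{\ell-1})$ is $\ell(w)=\ell$. Let $\rho$ be a probability measure on $\{1,2,\dots\}$ such that
$$cn^{-\alpha}\le\rho([n,\infty))\le Cn^{-\alpha}\qquad(n\ge1).\tag{2.3}$$
Put $\nu(w)=\rho(\ell(w))(2d)^{1-\ell(w)}$.

**Definition 1.** $\mathcal{FI}^{u,\rho}$ is the Poisson point process on paths with intensity $u\nu$, and its points are called fibers. An edge is open if a fiber traverses it. The cluster $\mathcal C(x)$ is the set of vertices joined to $x$ by open paths, including $x$ itself. The critical value is $u_*=\inf\{u:\mathbb P_u(|\mathcal C(0)|=\infty)>0\}$.

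This is the model of [4], with $u$ multiplied by a constant. The first edges of the fibers form a Bernoulli percolation, so $u_*<\infty$.

Fix an integer $b\ge2$ such that $\rho((L,bL])\gtrsim L^{-\alpha}$ for all real $L\ge1$. We record two hitting estimates.

First, since $g*e_S\le 1$, we have $P_x(X[0,n)\text{ meets }S)\ge\sum_{m<n}(p_m*e_S)(x)$. Apply this twice. If $S,S'$ lie in a box $Q$ with side in $[\sqrt n,K\sqrt n]$ and $n$ is large, then
$$\nu\{w_0\in Q,\ 2n<\ell\le2bn,\ w\text{ meets }S\text{ and }S'\}\ge c_Kn^{2-\alpha-d/2}\,\mathrm{cap}(S)\,\mathrm{cap}(S').\tag{2.4}$$
Second, by (2.2),
$$\nu\{2n<\ell\le2bn,\ w\text{ first visits }S\text{ before time }n,\text{ at }x\}\gtrsim n^{1-\alpha}e_S(x),\tag{2.5}$$
and the $n$ points starting from that visit form a simple random walk from $x$.

**Intensities.** An *intensity* is a measure $\mu=f(\ell)\nu$ with $f\geq 0$ bounded. Its restriction to $\{\ell\le L\}$ is $\mu_L$, and we say that $\mu$ has cut-off $L$ if $\mu=\mu_L$. For the Poisson process with intensity $\mu$, put
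$$\tau(x)=\mathbb P(0\leftrightarrow x),\qquad \chi=\chi(\mu)=\|\tau\|_1=\mathbb E|\mathcal C(0)|.$$
For a path $z$, let $U(z)$ be the union of the clusters that meet $z$. Auxiliary random walks are always independent of the fibers. The symbol $\sum^\circ$ denotes a sum over paths starting at $0$.

We use the Mecke formula, the Margulis–Russo formula and the Harris inequality [18]. We also use the BK inequality [3]: the probability that several increasing events are witnessed by disjoint finite sets of fibers is at most the product of their probabilities.

**Chains.** A *link* is a fiber $w$ together with an entrance time $i$ and an exit time $j$. Its *span* is $|i-j|$. We have $x\leftrightarrow y$ if and only if there is a *chain* from $x$ to $y$. This is a sequence of links in distinct fibers, each entered where the previous one is left. It is empty if $x=y$. The span of a chain is the largest span of its links.

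Given two intensities, cut a chain for $\mu+\mu'$ at its $\mu'$-fibers. By Mecke and BK,
$$\tau_{\mu+\mu'}\le\sum_{k\ge0}\tau_\mu*(G*\tau_\mu)^{*k},\qquad G(x)=\sum\nolimits^\circ_w\mu'(w)\,\#\{(i,j):w_j-w_i=x\}.\tag{2.6}$$
Hence, whenever the denominator is positive,
$$\chi(\mu+\mu')\le\frac{\chi(\mu)}{1-\chi(\mu)\sum^\circ_w\mu'(w)\ell(w)^2}.\tag{2.7}$$
In particular, $s\mapsto\chi(\mu+s\mu')\in[1,\infty]$ is continuous, and it is locally Lipschitz where finite.

Let $u_c=\sup\{u:\chi(u\nu)<\infty\}$ and $m_2=\sum_\ell\ell^2\rho(\ell)$. Then $1/m_2\le u_c\le u_*$ and $\chi(u_c\nu)=\infty$. We write $\mathcal C_L$, $\tau_L$ and $\chi_L$ for the objects associated with $u_c\nu_L$. By (2.7),
$$\chi(u\nu)\gtrsim(u_c-u)^{-1}\quad(u<u_c),\qquad \chi_L\gtrsim L^{\alpha-2}.\tag{2.8}$$

**The tree-graph inequality.** Put $\Gamma(x)=\mathbf 1_0(x)+\sum^\circ_w\mu(w)\ell(w)\,\#\{(i,j):w_j-w_i=x\}$. For $f\le2u_c$, (2.3) gives
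$$\Gamma\lesssim\sum_{m\ge0}(m+1)^{2-\alpha}p_m,\qquad\text{and }\|\Gamma\|_1\lesssim L^{3-\alpha}\text{ if }\mu\text{ has cut-off }L.\tag{2.9}$$
Any three vertices of a nontrivial cluster are joined by disjoint chains to a common fiber. As in [2], Mecke and BK therefore give
$$\sum_y\mathbb P(x\leftrightarrow x'\leftrightarrow y)\le\chi\,(\tau*\Gamma*\tau)(x'-x),\qquad \mathbb E|\mathcal C(0)|^2\le\chi^3\|\Gamma\|_1.\tag{2.10}$$

## 3. Main results

**Theorem 1.** Let $2<\alpha<3$ and $d>2\alpha$, and let $\rho$ satisfy (2.3). Then
$$\mathbb E_u|\mathcal C(0)|\asymp(u_*-u)^{-1}\qquad(0\le u<u_*),\tag{3.1}$$
$$\mathbb P_{u_*}(|\mathcal C(0)|\ge n)\asymp n^{-1/(\alpha-1)}\qquad(n\ge1),\tag{3.2}$$
$$\mathbb P_u(|\mathcal C(0)|=\infty)\asymp(u-u_*)^{1/(\alpha-2)}\qquad(u_*\le u\le2u_*).\tag{3.3}$$

**Theorem 2.** Under the same assumptions,
$$\mathbb P_{u_*}(0\leftrightarrow x)\asymp|x|^{2\alpha-4-d}\qquad(x\ne0),\tag{3.4}$$
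$$\mathbb P_{u_*}(\mathcal C(0)\not\subset B(0,r))\asymp r^{-2}\qquad(r\ge1).\tag{3.5}$$

The theorems cover all $\alpha\in(2,3)$ when $d\ge6$, and all $\alpha\in(2,5/2)$ when $d=5$.

**Corollary 1.** The expected cluster size is finite for every $u<u_*$, and there is no infinite cluster at $u_*$. In the usual notation for critical exponents,
$$\gamma=1,\qquad \beta=\frac1{\alpha-2},\qquad \delta=\alpha-1,\qquad \eta=6-2\alpha .$$

**Remark 2.** The states of two edges at distance $r$ have covariance $O(r^{4-2\alpha-d})$, which is summable. Even so, $\beta$, $\delta$ and $\eta$ differ from the values $1$, $2$ and $0$ of high-dimensional Bernoulli percolation, however large $d$ is.

**Remark 3.** A box of side $R$ contains about $R^{d-2\alpha}$ fibers of size comparable to $R^2$. The condition $d>2\alpha$ says that such fibers are plentiful. Our exponents satisfy the hyperscaling inequality $2-\eta\le d(\delta-1)/(\delta+1)$ only when $d\ge2\alpha$, so we expect $2\alpha$ to be the upper critical dimension. We prove nothing for $d\le2\alpha$, for $\alpha\geq 3$, or for geometric lengths.

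The proofs are arranged as follows. We work with $u_c$ throughout, and show that $u_c=u_*$ in Section 5.3.

- Section 4 bounds the screening, proves that $\chi_L\asymp L^{\alpha-2}$, and deduces (3.1).
- Section 5 proves (3.2) and (3.3). The infinite cluster is built from a sequence of ever longer fibers.
- Section 6 shows that $\tau_L$ is concentrated at distances $O(\sqrt L)$, and deduces Theorem 2.

## 4. Proof of the susceptibility estimate

### 4.1. A differential inequality

For an intensity with $\chi<\infty$, define the screening factor and the open triangle by
$$\Lambda=\frac1\chi\,\mathbb E\Big[|\mathcal C(0)|\sum_{v\in\mathcal C(0)}g(v)\Big],\qquad \Delta(n)=\|p_n*\tau*\Gamma*\tau*\Gamma*\tau\|_\infty .$$
By (2.10), $\Lambda\le(g*\tau*\Gamma*\tau)(0)$.

**Lemma 4.1.** For almost every $s$ with $\chi=\chi(\mu+s\mu')<\infty$, and every $n\ge1$,
$$\frac{d\chi}{ds}\ge\mu'\{w_0=0,\ \ell\ge3n\}\;n^2\chi^2\Big(\frac1{4\Lambda^2}-\Delta(n)\Big),$$
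where $\Lambda$ and $\Delta$ refer to $\mu+s\mu'$.

*Proof.* By the Margulis–Russo formula and translation invariance,
$$\frac{d\chi}{ds}=\sum\nolimits^\circ_w\mu'(w)\sum_{y,y'}\mathbb P(y\leftrightarrow w,\ y'\leftrightarrow w,\ y\not\leftrightarrow y').$$
We keep only paths with $\ell\ge3n$. We require $y$ to be connected to $z=w[0,n)$, and $y'$ to $z'=w[2n,3n)$.

Given $\mathcal C(y)=A$, the fibers avoiding $A$ form a Poisson process, which we obtain from an independent configuration by deleting the fibers that meet $A$. The deletion can spoil a chain from $w_j$ to $y'$ only if $y'=w_j\in A$ or some fiber of the chain meets $A$. By Mecke and BK, the conditional expected number of $y'\notin A$ connected to $z'$ is thus at least
$$\mathbb E|U(z')|-\chi\sum_{2n\le j<3n}\ \sum_{a\in A}(\tau*\Gamma)(a-w_j).$$
Sum over $y$ and apply (2.10) to $w_i,a,y$. The contribution of $w$ is at least
$$\mathbb E|U(z)|\,\mathbb E|U(z')|-\chi^2\sum_{i<n}\ \sum_{2n\le j<3n}(\tau*\Gamma*\tau*\Gamma*\tau)(w_j-w_i).\tag{4.1}$$
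The increments of $z$ and $z'$ are independent. So the average of (4.1) over the walk is at least $(\mathbb E|U(X[0,n))|)^2-\chi^2n^2\Delta(n)$.

Finally, let $N_y=\#\{i<n:X_i\leftrightarrow y\}$. Then $\sum_y\mathbb EN_y=n\chi$ and $\sum_y\mathbb EN_y^2\le2n\chi\Lambda$. By Cauchy–Schwarz,
$$\mathbb E|U(X[0,n))|\ge n\chi/(2\Lambda),\tag{4.2}$$
which completes the proof. ∎

### 4.2. A first bound on the screening factor

Put $u_1=1/(4m_2)$.

**Proposition 4.2.** The following holds for all large $L$. Let $\mu=f(\ell)\nu$ have cut-off $bL$, with $f\le2u_c$ and with $f\ge u_1$ on $[1,L]$. If $\chi(\mu)\le(bL)^{\alpha-2+\zeta}$, then $\Lambda\le L^{\zeta/4}$.

The idea is to look at the scale where clusters are densest. If they were too dense there, they would have almost full capacity. Fibers of that scale would then glue them together, and the next scale would be denser still.

*Proof.* Call a quantity *negligible* if it is $O(L^{-k})$ for every $k$, uniformly in $\mu$. For a box $Q$ of dyadic side $R$, let $M(Q)$ be the maximum of $|\mathcal C\cap Q|$ over all clusters $\mathcal C$. Put
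$$V(R)=\mathbb EM(Q),\qquad A=\sup_{R\text{ dyadic}}V(R)/R^{d-2}\ge1.$$
By (2.9) and (2.10), $V(R)^3\le R^d\,\mathbb E|\mathcal C(0)|^2\lesssim R^dL^{2\alpha-3+3\zeta}$. Since $2\alpha+3\zeta<d$, this gives $V(R)<R^{d-2}$ whenever $2bR^2>L$. Thus the supremum is attained, at some $R$ with $2bR^2\le L$.

In Steps 1 and 2, $Q$ is a box of dyadic side $R\le L^2$. For a deterministic path $z$, we put $h(z)=\mathbb E|U(z)\cap Q|$. This is subadditive under concatenation.

*Step 1: the volume collected by a walk.* We claim that
$$E_x\,h(X[0,n))\lesssim AR^{d-2}\log L\qquad\text{for all }x\text{ and all }n\le bL.\tag{4.3}$$

Suppose first that $n\le\min\{3R^2,L/b\}$. Let $N$ count the fibers that start in $x+[0,R)^d$ and have size in $(n,bn]$. It is Poisson with mean $m\gtrsim R^dn^{-\alpha}\gtrsim1$. Let $Q'$ be a box of side $2R$ containing $Q+[0,R)^d$. By translation invariance and Mecke,
$$m\,E_xh(X[0,n))\le\mathbb E[N\,M(Q')]\lesssim(m+\log L)V(2R).$$
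The last step splits according to whether $N\le C(m+\log L)$, and uses the Poisson tail. This proves (4.3) in the present case.

Next consider the times in $[r^2,4r^2)\cap[0,\lfloor L/b\rfloor)$ for a dyadic $r\ge R$, and suppose that there are $n'\geq 1$ of them. By the case just proved, the function $\varphi(v)=\mathbb P(v\in U(X[0,n')))$, with $X_0=0$, has mass $O(Ar^{d-2}\log L)$ on every box of side $r$. The Gaussian bound gives $\|p_{r^2}*\varphi\|_\infty\lesssim Ar^{-2}\log L$. These times therefore contribute $O(AR^dr^{-2}\log L)$.

Summing over $r$ proves (4.3) for $n\le L/b$. Subadditivity and the Markov property extend it to $n\le bL$.

*Step 2: tightness.* We claim that
$$\mathbb P\big(M(Q)>AR^{d-2}\log^8L\big)\text{ is negligible.}\tag{4.4}$$
We adapt the argument of [14]. An extra estimate is needed because a fiber cannot be divided between disjoint witnesses.

Let $H=CAR^{d-2}\log L$ with $C$ large. By Markov's inequality and (4.3), $\mathbb P(M(Q)\ge H)\le\frac12$ and $P_x(h(X[0,n))\ge H)\le\frac12$ for all $x$ and $n\le bL$. Also $h\le V(R)\le H$ on one-point paths. Put $k=\lceil\log^2L\rceil$ and $H'=2(k+1)H$. Note that $\sum_z\mu(z)h(z)\lesssim|Q|\chi$, which is polynomial in $L$. The following three events have negligible probability.

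(a) *Some fiber $z$ has $h(z)\ge H'$.* Cut a walk each time the current piece first reaches $h\ge H$. Every piece has $h<2H$, so $h(z)\ge H'$ requires $k+1$ complete pieces. By the strong Markov property, $\mu\{h\ge H'\}\le2^{-k}\sum_z\mu(z)h(z)$.

(b) *For some fiber $z$ with $h(z)<H'$, the event $\{|U(z)\cap Q|\ge2H'\}$ has $k+1$ disjoint witnesses among the other fibers.* For a fixed $z$, that event has probability at most $\min\{\frac12,h(z)\}$. Mecke and BK give the same bound as in (a).

(c) *The event $\{M(Q)\ge H\}$ has $k$ disjoint witnesses.* By BK, this has probability at most $2^{-k}$.

Suppose that none of (a)–(c) occurs, and let $\mathcal C$ be a nontrivial cluster. Take a rooted spanning tree of the intersection graph of its fibers. Assign each vertex of $\mathcal C\cap Q$ to one fiber containing it, and weight each fiber by the number of vertices assigned to it. Repeatedly remove the subtree of a deepest fiber whose remaining subtree has weight at least $H$. By (c), fewer than $k$ subtrees are removed, and the remainder has weight less than $H$.

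A removed subtree consists of a fiber $z$, of weight at most $h(z)<H'$, and of branches that meet $z$, each of weight less than $H$. Group the branches greedily into families with weight in $[2H',2H'+H)$. By (b), there are at most $k$ complete families. So the subtree has weight $O(k^2H)$, and $|\mathcal C\cap Q|\lesssim k^3H$. This proves (4.4).

*Step 3: $A\le L^{\zeta/8}$.* Suppose not, and let $R$ attain the supremum. Since $V(R)\le R^d$, we have $R^2>L^{\zeta/8}$. Hence $q=R^{d-2\alpha}$ is at least a positive power of $L$.

Divide a box $Q$ of side $4R$ into $4^d$ boxes $Q_i$ of side $R$. The number of fibers that start in $Q$ and have size in $(2R^2,2bR^2]$ is Poisson with mean of order $q$. Set each of them aside independently with probability $q^{-2/3}$, and call the remaining configuration $\omega^-$. The total variation distance between the laws of $\omega^-$ and of the full configuration is $O(q^{-2/3}\sqrt q)=O(q^{-1/6})$. This use of square-root fluctuations is in the spirit of [1].

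Let $S_i$ be a largest intersection of an $\omega^-$-cluster with $Q_i$. Since $V(R)=AR^{d-2}$, the total variation bound and (4.4) give $\mathbb E|S_i|\ge(1-o(1))V(R)$.

Apply (4.4) to all boxes of dyadic side $r\le R$ that meet $Q$. Outside a negligible event determined by $\omega^-$, each $S_i$ has at most $Ar^{d-2}\log^8L$ points in each such box. Then $\mathcal E(S_i)\lesssim|S_i|A\log^9L$. Call $S_i$ *large* if $|S_i|\ge V(R)/2$. By (2.1), a large $S_i$ has capacity at least $R^{d-2}/\log^{10}L$.

As in the coarse-graining of [7], sets of this capacity are easy to join. By (2.4), the number of set-aside fibers that meet two given large sets is Poisson with mean at least $cq^{1/3}/\log^{20}L$. So all large sets lie in a single cluster, except with negligible probability. Therefore
$$V(4R)\ge\sum_i\big(\mathbb E|S_i|-V(R)/2\big)-1\ge4^dV(R)/3>A(4R)^{d-2},$$
which is a contradiction.

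*Step 4.* By Steps 2 and 3, the sum of $g$ over $\mathcal C(0)\cap B(0,L^2)$ is $O(L^{\zeta/8}\log^9L)$ outside a negligible event. This sum is always $O(L^4)$, and $\mathbb E|\mathcal C(0)|^2\lesssim L^4$. By Cauchy–Schwarz, the exceptional event contributes negligibly to $\Lambda$. The points outside $B(0,L^2)$ contribute at most $CL^{-2(d-2)}\mathbb E|\mathcal C(0)|^2\le1$. ∎

### 4.3. Truncated susceptibilities

Let $\mathcal M$ be the set of intensities $f(\ell)\nu$ with $\sup f\le\min\{2u_c,\,2\inf f\}$.

**Lemma 4.3.** There is $L_*$ such that, for $\mu\in\mathcal M$ and $L\ge L_*$,
$$\chi(\mu_L)\ge L^{\alpha-2+\zeta}\quad\Longrightarrow\quad\chi(\mu_{bL})>(bL)^{\alpha-2+\zeta}.$$

*Proof.* Replacing $\mu$ by a smaller multiple, we may assume that $\chi(\mu_L)=L^{\alpha-2+\zeta}$. Since this exceeds $2$, (2.7) forces $\sup f\ge1/(2m_2)$, and so $f\ge u_1$.

Suppose that the conclusion fails, and interpolate linearly between $\mu_L$ and $\mu_{bL}$. Along the interpolation, $\Lambda\le L^{\zeta/4}$ by Proposition 4.2. With $n=\lfloor L/3\rfloor$, we also have
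$$\Delta(n)\le\|p_n\|_\infty\,\chi^3\|\Gamma\|_1^2\lesssim L^{\alpha-d/2+3\zeta}=o(L^{-\zeta/2}).$$
Lemma 4.1 gives $d\chi/ds\gtrsim L^{2-\alpha-\zeta/2}\chi^2$. Integrating, we get $\chi(\mu_L)\lesssim L^{\alpha-2+\zeta/2}$, which is false for large $L$. ∎

Call an intensity $\mu$ *admissible* if $f\le2u_c$ and $\chi(\mu_L)\le(bL_*L)^{\alpha-2+\zeta}$ for all $L\ge1$. Every intensity below an admissible one is admissible. Iterating Lemma 4.3 gives two sources of admissible intensities.

- **(A1)** The intensity $u\nu$ is admissible for $u<u_c$, since otherwise its susceptibility would be infinite. By monotone convergence, so is $u_c\nu$.
- **(A2)** If $\mu\in\mathcal M$, $L\ge L_*$ and $\chi(\mu_L)\le L^{\alpha-2+\zeta}$, then $\mu_L$ is admissible. Indeed, the same inequality holds at all scales $Lb^{-j}\ge L_*$.

### 4.4. Diagram bounds and conclusion

Let $\tau^{[n]}(x)$ be the probability that there is a chain from $0$ to $x$ with span at most $n$. Cutting such a chain at the fibers of size greater than $L$ gives
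$$\tau^{[n]}\le\sum_{k\ge0}\tau_{\mu_L}*(G^{L,n}*\tau_{\mu_L})^{*k},\qquad G^{L,n}=CL^{1-\alpha}\sum_{m\le n}p_m.\tag{4.5}$$
Cutting an arbitrary chain at a link of largest span gives
$$\tau\le\mathbf 1_0+\sum_{n\text{ dyadic}}\tau^{[n]}*G_n*\tau^{[n]},\qquad G_n=Cn^{1-\alpha}\sum_{n/2<m\le n}p_m.\tag{4.6}$$

**Lemma 4.4.** Uniformly over admissible intensities and $m\ge0$,
$$\Delta(m)\lesssim(m+1)^{-\kappa},\qquad \|p_m*\tau*\Gamma*\tau\|_\infty\lesssim(m+1)^{-1-\kappa},\qquad \|p_m*\tau*g*\tau\|_\infty\lesssim(m+1)^{\alpha-3}.$$
In particular, $\Lambda\lesssim1$ when $\chi<\infty$. The first two bounds remain valid with $\Gamma+\mathbf 1_{B(0,k)}$ in place of $\Gamma$, with constants depending on $k$.

*Proof.* Take $L=(Kn)^{1/(1-\zeta)}$ in (4.5), with $K$ a large constant. Then $\chi(\mu_L)\|G^{L,n}\|_1\le CnL^{\zeta-1}\le\frac12$. Hence $\|\tau^{[n]}\|_1\le2\chi(\mu_L)\lesssim n^{\alpha-2+3\zeta}$.

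Say that $F\geq0$ has *order* $a>0$ if $F\le\sum_{n\text{ dyadic}}F_n$, where $F_n\geq 0$, $\|F_n\|_1\lesssim n^a$ and $\|F_n\|_\infty\lesssim n^{a-d/2}$. Orders add under convolution, as one sees by grouping the terms according to the larger index. If $F$ has order $a<d/2$, then splitting the sum at $n=m$ gives $\|p_m*F\|_\infty\lesssim(m+1)^{a-d/2}$.

By (4.6), $\tau$ has order $\alpha-2+6\zeta$. By (2.9), $\Gamma$ and $\Gamma+\mathbf 1_{B(0,k)}$ have order $3-\alpha$. The function $g$ has order $1$. The three convolutions in the statement therefore have orders $\alpha+18\zeta$, $\alpha-1+12\zeta$ and $2\alpha-3+12\zeta$. The bounds follow because $d/2-\alpha\ge40\zeta$. ∎

By Lemmas 4.1 and 4.4, there is $n_*$ such that
$$\frac{d\chi}{ds}\gtrsim\mu'\{w_0=0,\ \ell\ge3n\}\,n^2\chi^2\qquad(n\ge n_*)\tag{4.7}$$
along any segment of admissible intensities with finite susceptibility.

Apply (4.7) to $u\nu$ with $n=n_*$. This gives $\chi(u\nu)\lesssim(u_c-u)^{-1}$. Together with (2.8), it proves (3.1) with $u_c$ in place of $u_*$.

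Next apply (4.7) between $u_c\nu_L$ and $u_c\nu_{bL}$, with $n=\lfloor L/3\rfloor$. This gives $1/\chi_L\gtrsim L^{2-\alpha}$. Together with (2.8), it yields
$$\chi_L\asymp L^{\alpha-2}.\tag{4.8}$$

## 5. Proof of the volume and percolation probability estimates

### 5.1. The volume tail and the upper bound in (3.3)

Let $u\le2u_c$. The cluster of $0$ under $u\nu$ differs from its cluster under $u\nu_L$ only if the latter meets a fiber of size greater than $L$. This has probability $O(\chi(u\nu_L)L^{1-\alpha})$.

At $u=u_c$, (4.8) and Markov's inequality then give
$$\mathbb P_{u_c}(|\mathcal C(0)|\ge n)\lesssim L^{-1}+L^{\alpha-2}/n.$$
The choice $L=n^{1/(\alpha-1)}$ proves the upper bound in (3.2).

At $u=u_c+\varepsilon$, take $L=c\,\varepsilon^{-1/(\alpha-2)}$ with $c$ small. Then $\chi(u\nu_L)\le2\chi_L$ by (2.7). So $\mathbb P_u(|\mathcal C(0)|=\infty)\lesssim1/L$, which is the upper bound in (3.3).

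For the lower bound in (3.2), take $L=Kn^{1/(\alpha-1)}$. By the upper bound and (4.8), if $K$ is a large constant then
$$\mathbb E\big[|\mathcal C_L(0)|;\,|\mathcal C_L(0)|<n\big]\le Cn^{(\alpha-2)/(\alpha-1)}\le\chi_L/2.$$
By Cauchy–Schwarz and (2.10),
$$\mathbb P(|\mathcal C_L(0)|\ge n)\gtrsim\frac{\chi_L^2}{\chi_L^3L^{3-\alpha}}\gtrsim\frac1L.$$

### 5.2. Capacities of clusters

**Lemma 5.1.** Let $\mu$ be admissible with cut-off $L$, and let $U_n=U(X[0,n))$.

(a) If $n^{\alpha-2}\le\chi$, then $\mathbb E\,\mathrm{cap}(U_n)\gtrsim n\chi$.

(b) If $\chi=KL^{\alpha-2}$ with $K\ge1$, and $n=KL$, then $\mathbb P(\mathrm{cap}(U_n)\ge c_1n\chi)\ge c_1$, where $c_1>0$ does not depend on $K$.

(c) Let $S=\mathcal C(0)\cap B$ for a deterministic set $B$. If $\mathbb E|S|\ge\chi/2$, then $\mathbb E\min\{\mathrm{cap}(S),\chi^2L^{3-\alpha}\}\gtrsim\chi$.

*Proof.* By (2.1) and Cauchy–Schwarz, $\mathbb E\,\mathrm{cap}(S)\ge(\mathbb E|S|)^2/\mathbb E\,\mathcal E(S)$ for any random finite set $S$. By translation invariance, $\mathbb E\,\mathcal E(\mathcal C(0))=\Lambda\chi\lesssim\chi$.

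(a) Treat separately the pairs of points in the same cluster and in different clusters. By BK and Lemma 4.4,
$$\mathbb E\,\mathcal E(U_n)\le n\Lambda\chi+2n\sum_{m<n}(p_m*\tau*g*\tau)(0)\lesssim n\chi+n^{\alpha-1}\lesssim n\chi.$$
Now use (4.2).

(b) The hypothesis of (a) holds because $\alpha<3$. By BK and (2.10), $\mathbb E|U_n|^2\le n^2\chi^2+n\chi^3\|\Gamma\|_1\lesssim n^2\chi^2$. Apply the Paley–Zygmund inequality to $\mathrm{cap}(U_n)\le|U_n|$.

(c) We have $\mathbb E\,\mathrm{cap}(S)\gtrsim\chi$. By (2.10), the event $\{\mathrm{cap}(S)>t\chi^2L^{3-\alpha}\}$ contributes $O(\chi/t)$ to this expectation. Take $t$ to be a large constant. ∎

### 5.3. The lower bound in (3.3)

Let $u=u_c+\varepsilon$ with $\varepsilon$ small, and let $L_0=\lceil C_0\varepsilon^{-1/(\alpha-2)}\rceil$. We show that $\mathbb P_u(|\mathcal C(0)|=\infty)\gtrsim1/L_0$. This also gives $u_c=u_*$.

*Step 1: truncated models with large susceptibility.* We claim that $\chi(u\nu_{L_0})\ge L_0^{\alpha-2+\zeta}$ if $C_0$ is large. Otherwise $u\nu_{L_0}$ is admissible by (A2). Then (4.7) with $n=n_*$ gives $1/\chi_{L_0}\gtrsim\varepsilon$, contrary to (2.8).

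Split the fibers into two independent processes. The *reserve* has intensity $\frac u2(\nu-\nu_{L_0})$. The rest, denoted by $\omega^*$, has an intensity $\mu^*\in\mathcal M$. By Lemma 4.3, $\chi(\mu^*_L)\ge L^{\alpha-2+\zeta}$ for all $L=b^kL_0$.

Let $D$ and $K$ be large integers, to be chosen in this order. Take $\varepsilon$ so small that $L_0^\zeta\ge K$. Let $B\geq b$ be a power of $b$ with $B^\zeta\ge D$, and let $a=(3-\alpha)/4$. For $j\geq 0$, put
$$K_j=KD^j,\qquad L_j=L_0B^j,\qquad n_j=K_jL_j,\qquad m_j=\lceil K_j^a\rceil,\qquad N_j=2m_jn_j.$$
Since $K_j\le L_j^\zeta$, there is $s_j\le1$ such that
$$\chi^{(j)}:=\chi(s_j\mu^*_{L_j})=K_jL_j^{\alpha-2}.$$
The intensity $s_j\mu^*_{L_j}$ is admissible by (A2). We realize it as a thinning $\omega^j$ of $\omega^*$, using independent marks.

*Step 2: successful paths.* A reserve fiber has *level* $j$ if its size lies in $(2N_j,2bN_j]$. These ranges are disjoint. Fix $J\geq1$, and declare every path $J$-successful. For $j<J$, a path is *$j$-successful* if it is connected in $\omega^*$ to a level-$(j+1)$ fiber that has a $(j+1)$-successful subpath. This is an increasing event, determined by $\omega^*$ and the levels above $j$.

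Let $q_j$ be the probability that $X[0,N_j)$ is not $j$-successful, so that $q_J=0$. Let $H_j$ be the set of $x$ such that, given the fibers, the walk $X[0,N_j)$ from $x$ is $j$-successful with probability at least $\frac12$. The event $\{x\in H_j\}$ is increasing, and $\mathbb P(x\notin H_j)\le2q_j$.

Condition on $\omega^*$ and the levels above $j$, and let $S\subset H_j$ be finite. By (2.5), with probability at least
$$1-\exp\big(-cN_j^{1-\alpha}\mathrm{cap}(S)\big),\tag{5.1}$$
the set $S$ meets a level-$j$ fiber that has a $j$-successful subpath.

*Step 3: a recursion.* We claim that
$$q_j\le C_1(q_{j+1}+K_j^{-a}),\tag{5.2}$$
where $C_1$ does not depend on $D$, $K$ or $J$.

Inside $X[0,N_j)$, choose $m_j$ segments of size $n_j$, separated by gaps of size $n_j$. Let $U^1,\dots,U^{m_j}$ be the unions of the $\omega^j$-clusters that meet them. Let $E_i=\{\mathrm{cap}(U^i)\ge c_1n_j\chi^{(j)}\}$. By Lemma 5.1(b), $\mathbb P(E_i)\ge c_1$.

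If two segments are not connected in $\omega^j$ and both of their events occur, then these events occur disjointly. The two segments have independent increments. So, by BK, the covariance of the two events is at most
$$n_j^2\|p_{n_j}\|_\infty\,\chi^{(j)}\lesssim K_jL_j^{\alpha-d/2}\le K_j^{-1}.$$
By Chebyshev's inequality, at least $c_1m_j/2$ of the events $E_i$ occur, except with probability $O(K_j^{-a})$.

By the Harris inequality, $\mathbb E|U^i\setminus H_{j+1}|\le2q_{j+1}n_j\chi^{(j)}$. By Markov's inequality,
$$\sum_i|U^i\setminus H_{j+1}|\le\tfrac14c_1^2m_jn_j\chi^{(j)},$$
except with probability $O(q_{j+1})$.

Outside these two exceptional events, some $i$ satisfies
$$\mathrm{cap}(U^i\cap H_{j+1})\ge\mathrm{cap}(U^i)-|U^i\setminus H_{j+1}|\ge\tfrac12c_1n_j\chi^{(j)}.$$
Apply (5.1) at level $j+1$ to this set. Since $2-(1+a)(\alpha-1)\ge2a$, we have $N_{j+1}^{1-\alpha}n_j\chi^{(j)}\ge c_DK_j^{2a}$. If $K$ is large in terms of $D$, the failure probability in (5.1) is at most $K_j^{-a}$. This proves (5.2).

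Choose $D$ with $D^a\ge2C_1$. Iterating (5.2) gives $q_0\le2C_1K^{-a}$.

*Step 4: connecting the origin.* Let $S$ be the cluster of $0$ in $\omega^0$. By Lemma 5.1(c) and the Harris inequality,
$$\mathbb E\min\{\mathrm{cap}(S\cap H_0),K^2L_0^{\alpha-1}\}\ge(c-2q_0)\chi^{(0)},$$
where $c$ does not depend on $K$. Fix $K$ so large that $4q_0\le c$. By (5.1), the origin is connected to a level-$J$ fiber with probability at least $c'L_0^{1-\alpha}\chi^{(0)}\gtrsim1/L_0$, uniformly in $J$.

With at least this probability, the connection occurs for infinitely many $J$. A finite set meets only finitely many fibers almost surely, so $\mathcal C(0)$ is then infinite. This completes the proof of Theorem 1. ∎

## 6. Proof of the two-point and one-arm estimates

In this section, $u=u_c=u_*$.

### 6.1. Localization of the truncated model

**Proposition 6.1.** There is $c_2>0$ such that $\sum_x\tau_L(x)e^{c_2|x|/\sqrt L}\lesssim L^{\alpha-2}$ for all $L\ge1$.

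We follow the spread of the two-point function as longer fibers are added, in the spirit of [10, 17]. This requires upper and lower bounds on the derivative whose constants almost agree. To absorb the local screening, we replace the two endpoints by short random walks.

*Proof.* Fix $\vartheta\in(0,\frac1{10})$ with $(\alpha-2)(1+10\vartheta)<1$. Let $Z,Z'$ be independent walks of size $k$ from $0$, where $k$ is a large constant. For $L\ge L_1(k)$, consider the intensities $u\nu_L+su(\nu_{bL}-\nu_L)$ with $s\in[0,1]$. They are admissible. For $t\geq 0$ with $t^2L\le1$, define
$$\sigma(x)=\mathbb P(Z\leftrightarrow x+Z'),\qquad S=\|\sigma\|_1,\qquad F=\sum_x\sigma(x)\cosh(tx_1),$$
and put $I=u\sum_{L<\ell\le bL}\rho(\ell)(\ell/k)^2$.

The function $\sigma$ is symmetric, $\tau\le\sigma$, and $S\le k^2\chi$. By (2.2) and Lemma 5.1(a),
$$S\ge k\,\mathbb E\,\mathrm{cap}(U(Z'))\ge ck^2\chi,\tag{6.1}$$
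with $c$ independent of $k$. Below, primes on $S$, $F$ and $Y$ denote derivatives in $s$.

*Step 1: $S'\ge(1-\vartheta)IS^2$.* Two points connected to $y+Z$ lie either in one cluster or in two. So (2.10) and BK give
$$\sum_y\mathbb P(y+Z\leftrightarrow x,\ y+Z\leftrightarrow x')\le\Big(k\chi\,\tau*\Gamma*\tau+k^2\,\tau*\mathbf 1_{B(0,k)}*\tau\Big)(x'-x).\tag{6.2}$$

Let $h(w)=\sum_y\mathbb P(y+Z\leftrightarrow w)$ and $\Gamma_k=\Gamma+\mathbf 1_{B(0,k)}$. Repeat the derivation of (4.1) with $y+Z$ and $y'+Z'$ in place of $y$ and $y'$, with $A=U(y+Z)$, and with $z=z'=w$. A connection from $w_j$ to $y'+Z'$ is now spoiled only if a fiber of the chain, or $y'+Z'$ itself, meets $A$. The loss is therefore at most $C_k\chi\sum_j\sum_{a\in A}(\tau*\Gamma_k)(a-w_j)$. Using (6.2) in place of (2.10), we obtain
$$S'\ge u\sum\nolimits^\circ_{L<\ell(w)\le bL}\nu(w)\Big[h(w)^2-C_k\chi^2\sum_{i,j}(\tau*\Gamma_k*\tau*\Gamma_k*\tau)(w_j-w_i)\Big].$$
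By Lemma 4.4, the subtracted term has mean at most $C_k\chi^2L^{2-\kappa}$.

To bound the mean of $h(w)$, divide $w$ into consecutive blocks of size $k$. A full block has mean $h$-value $S$. For each $m\geq1$, there are at most $\lceil\ell/k\rceil\min\{m,k\}$ pairs of times at distance $m$ that lie in different blocks. The Bonferroni inequality, (6.2) and Lemma 4.4 give
$$E_0h(X[0,\ell))\ge\lfloor\ell/k\rfloor S-\lceil\ell/k\rceil\big(Ck^{2-\kappa}\chi+C_k\big).$$
Choose $k$ large, and then $L_1$ large. The claim follows from (6.1), (4.8) and Jensen's inequality. From now on, $k$ and $L_1$ are fixed.

*Step 2: $(F-S)'\le(1+\vartheta)^2I(F^2-S^2)+Ct^2LIF^2$.* Let $\psi(x)=\cosh(tx_1)-1$. The addition formula for $\cosh$ gives
$$\psi(x+v)\le(1+\vartheta)\psi(x)+Ct^2\cosh(tx_1)\qquad(|v|\le k).\tag{6.3}$$
By Margulis–Russo and BK,
$$\frac{d\sigma(x)}{ds}\le u\sum_{L<\ell(w)\le bL}\nu(w)\,\mathbb P(Z\leftrightarrow w)\,\mathbb P(w\leftrightarrow x+Z').$$
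Extend $w$ by independent steps so that it consists of $N=\lceil\ell/k\rceil$ full blocks. Bound each of the two probabilities by a sum over blocks.

Consider two distinct blocks. Their shapes are independent of each other and of the walk that leads from the end of the earlier block to the start of the later one. The displacement within the earlier block has norm at most $k$, and we remove it using (6.3). Averaging over the shapes then leaves a convolution $\sigma*p_m*\sigma$ with $m\le bL$. By symmetry, its $\cosh$-transform is at most $F^2(1+Ct^2L)$. So this pair of blocks contributes at most
$$(1+\vartheta)(F^2-S^2)+Ct^2LF^2$$
to the sum against $\psi$.

If the two blocks coincide, we sum over their points and use $\mathbb P(Z\leftrightarrow v)\le\sigma(v)$. The contribution is then at most $k^2$ times the same quantity. Since $N^2+k^2N\le(1+\vartheta)(\ell/k)^2$ for large $L_1$, the claim follows.

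*Step 3.* Let $Y=F/S-1$. While $Y\le\vartheta$, Steps 1 and 2 give
$$Y'\le\frac{S'}S\big[(1+10\vartheta)Y+Ct^2L\big].$$
The function $Y$ is continuous, with values in $[0,\infty]$. This follows from monotone convergence and from (2.6) with the weight $e^{tx_1}$.

At the cut-off $L_1$, the fibers are bounded and $\chi$ is finite. So $\sigma$ decays exponentially, by Hammersley's argument [12] of cutting a chain where it first leaves a large ball. Hence $Y\lesssim t^2$ there, for small $t$.

Concatenate the interpolations between the cut-offs $L^{(j)}=b^jL_1$. By (4.8), $S\asymp(L^{(j)})^{\alpha-2}$ during the $j$-th interpolation. At the cut-off $L=L^{(J)}$, Grönwall's inequality gives
$$Y\lesssim t^2\sum_{j\le J}L^{(j)}\big(L/L^{(j)}\big)^{(\alpha-2)(1+10\vartheta)}\lesssim t^2L,$$
as long as $Y\le\vartheta$ up to that point. If $t=c_2/\sqrt L$ with $c_2$ small, continuity shows that this proviso holds throughout. Thus $F\le2S\lesssim L^{\alpha-2}$. The proposition follows from $\tau_L\le\sigma$, lattice symmetry and monotonicity in $L$. ∎

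Now take $L=Kn$ in (4.5), with $K$ a large constant, and use the submultiplicative weight $e^{c_2|x|/\sqrt L}$. The weighted mass of $G^{L,n}*\tau_L$ is $O(1/K)$. So, for some $c_3\in(0,1)$,
$$\sum_x\tau^{[n]}(x)e^{c_3|x|/\sqrt n}\lesssim n^{\alpha-2}.\tag{6.4}$$

### 6.2. Proof of (3.4)

The Gaussian bound gives $G_n(x)e^{c_3|x|/\sqrt n}\lesssim n^{2-\alpha-d/2}$. By (4.6) and (6.4), for $x\ne0$,
$$\tau(x)\lesssim\sum_{n\text{ dyadic}}n^{\alpha-2-d/2}e^{-c_3|x|/\sqrt n}\lesssim|x|^{2\alpha-4-d}.$$

For the lower bound, we may assume that $L=|x|^2$ is large. By Proposition 6.1 and (4.8), there is a constant $K$ such that the sets $S_y=\mathcal C_L(y)\cap B(y,K\sqrt L)$ satisfy $\mathbb E|S_y|\ge\chi_L/2$. The variables $\phi_y=\min\{\mathrm{cap}(S_y),L^{\alpha-1}\}$ are increasing, and $\mathbb E\phi_y\gtrsim L^{\alpha-2}$ by Lemma 5.1(c).

Condition on the fibers of size at most $L$. Note that $L^{2-\alpha-d/2}\phi_0\phi_x\le L^{\alpha-d/2}\le1$. So, by (2.4), a longer fiber meets both $S_0$ and $S_x$ with probability at least $cL^{2-\alpha-d/2}\phi_0\phi_x$. By the Harris inequality,
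$$\tau(x)\gtrsim L^{2-\alpha-d/2}\,\mathbb E\phi_0\,\mathbb E\phi_x\gtrsim L^{\alpha-2-d/2}.\qquad\blacksquare$$

### 6.3. Proof of (3.5)

For the lower bound, let $L=\lceil r^2\rceil$ with $r$ large. By (2.5), the fibers of size greater than $2L$ that meet $\mathcal C_L(0)$ and then travel farther than $2r$ have total intensity at least $cL^{1-\alpha}\mathrm{cap}(\mathcal C_L(0))$. By Lemma 5.1(c), such a fiber exists with probability at least $cL^{1-\alpha}\chi_L\gtrsim1/L$.

For the upper bound, let $\pi_n(r)$ be the probability that a chain of span at most $n$ leads from $0$ to a point outside $B(0,r)$. Fix a dyadic $n_0\asymp r^2$. Cutting a chain at its first link of span greater than $n_0$ gives
$$\mathbb P(\mathcal C(0)\not\subset B(0,r))\le\pi_{n_0}(r)+C\|\tau^{[n_0]}\|_1n_0^{1-\alpha}\le\pi_{n_0}(r)+Cr^{-2}.$$

We claim that, for dyadic $n$ and $0<s<r'$,
$$\pi_n(r')\le Cn^{-1}e^{-c_3s/\sqrt n}+C\pi_{n/2}(r'-s).\tag{6.5}$$
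A chain with no link of span greater than $n/2$ is covered by the second term. Otherwise, consider the last such link.

- If its exit point lies outside $B(0,s)$, discard the rest of the chain. The fibers of size greater than $n/2$ through a given entrance point have intensity $O(n^{1-\alpha})$. By (6.4), the contribution is at most
$$Cn^{1-\alpha}\sum_y\tau^{[n]}(y)\,P_y\Big(\max_{m\le n}|X_m|>s\Big)\lesssim n^{-1}e^{-c_3s/\sqrt n}.$$
- If its exit point lies in $B(0,s)$, then BK bounds the contribution by $\|\tau^{[n]}\|_1\|G_n\|_1\,\pi_{n/2}(r'-s)\lesssim\pi_{n/2}(r'-s)$.

This proves (6.5). Iterate it with $n=2^{-j}n_0$ and $s=s_j=c\,2^{-j/4}r$, where $c$ is chosen so that $\sum_js_j\le r/2$. The iteration ends with $\pi_{1/2}(r/2)=0$, and therefore
$$\pi_{n_0}(r)\le\sum_{j\ge0}C^{j+1}2^jn_0^{-1}\exp(-c\,2^{j/4})\lesssim r^{-2}.$$
This completes the proof of Theorem 2. ∎
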